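\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\F{\mathcal{F}}
\def\Sol{\mathcal{S}}
\def\Orb{\mathcal{O}}
\def\T{\mathcal{T}}
\def\th{\theta}
\def\ve{\varepsilon}
\def\Per{\mathrm{Per}}
\def\PVI{\mathrm{P}_{\mathrm{VI}}}
\title{\bf On Finite Orbits of Monodromy Subgroups of Painlev\'e VI}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend Iwasaki's rationality theorem and trigonometric Diophantine
conditions from the nonlinear monodromy group of the sixth Painlev\'e
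equation to all its non-elementary subgroups. For such a subgroup, the
number of points with finite orbit on a character variety is bounded
independently of the parameters, the Cayley cubic being the only
exception. If the growth rate of the subgroup is close enough to the
maximum, every finite orbit lies in a finite orbit of the whole group.
We also prove, in a uniform form, Abboud's conjecture on common periodic
points on Markov surfaces, and show that ``Zariski dense'' cannot be
replaced by ``infinite'' in it.
\end{abstract}

\section{Introduction}

Schwarz's list describes the hypergeometric equations whose solutions are
algebraic. Its counterpart for Painlev\'e VI was completed by Lisovyy and
Tykhyy \cite{LT}, after the work of many authors surveyed in \cite{Bo}.
Shortly before, Iwasaki \cite{Iw} had announced that a finite orbit of the
nonlinear monodromy with at least seven points forces the parameters to be
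rational, and that the coordinates of the orbit lie in $2\cos\pi\Q$.
Finite mapping class group orbits have since been classified for spheres
with more punctures \cite{LLL,BM} and in positive genus \cite{BGMW}.

These results concern the whole group, or a subgroup of finite index,
where powers of all Dehn twists are available. A subgroup of infinite index
may contain no twist at all, and much less is known about it. The closest
work is that of Abboud \cite{Ab1,Ab2}, which treats the one-parameter
family of Markov surfaces at transcendental and at certain special values
of the parameter. Related results hold for projective surfaces \cite{CD}
and for automorphisms of the plane \cite{DF,AZ}.

In this article we treat all subgroups and all parameters. The main
results are a uniform bound and a gap theorem for finite orbits
(\S\ref{sec:orbits}), the resulting extension of Iwasaki's theorems
(\S\ref{sec:rat}), and a uniform form of Abboud's conjecture
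(\S\ref{sec:per}). To prove them we expand the trace functions at infinity
(\S\ref{sec:exp}) and show that the coefficients are unbounded, except on
the Cayley cubic (\S\ref{sec:coef}). A large coefficient yields a monic
polynomial which is small on all finite orbits (\S\ref{sec:small}), and the
product formula then confines these orbits to a curve (\S\ref{sec:det}).
The proofs of the theorems do not use the classification \cite{LT}. We do
not compute our constants, so for the whole group that classification
remains more precise.

\section{Dynamics on Character Varieties}\label{sec:char}

We keep the notation of \cite{Iw}. For $\th\in\C^4$ let $\Sol(\th)$ be the
cubic surface
\[
x_1x_2x_3+x_1^2+x_2^2+x_3^2-\th_1x_1-\th_2x_2-\th_3x_3+\th_4=0 .
\]
For $\{i,j,k\}=\{1,2,3\}$ the involution $\sigma_i$ replaces $x_i$ by
$\th_i-x_jx_k-x_i$. These involutions generate a free product $G$ of three
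groups of order two. We write $|\gamma|$ for the word length in $G$, and
$G(2)$ for the subgroup of even words.

Put $\Lambda=\Z^2$, $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(1,1)$. As usual
\cite{CL}, we identify $G$ with the congruence subgroup of level two in
$PGL_2(\Z)$, acting on row vectors from the right, so that $\sigma_i$ is the
reflection with eigenvectors $e_j$, $e_k$. An element of infinite order is
{\sl hyperbolic} if it has an eigenvalue of modulus greater than one, and
{\sl parabolic} otherwise. Two elements of infinite order are
{\sl independent} if they have no common nontrivial power, or equivalently
no common eigenline. A subgroup is {\sl non-elementary} if it is not
virtually cyclic, or equivalently if it contains two independent hyperbolic
elements.

The Cayley cubic has parameter $\th^\circ=(0,0,0,-4)$. It is the quotient
of $(\C^\times)^2$ by $t\mapsto t^{-1}$, through
$x_i=-t^{e_i}-t^{-e_i}$, and $G$ acts by monomial maps. The periodic points
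of any hyperbolic element on it are therefore the images of the torsion
points, and they all have finite $G$-orbits.

\begin{problem}\label{prob}
Let $\Gamma\subset G$ be a subgroup and $\th\ne\th^\circ$. How many points
of $\Sol(\th)$ have a finite $\Gamma$-orbit? When must they have a finite
$G$-orbit?
\end{problem}

\section{Finite Orbits of Subgroups}\label{sec:orbits}

\begin{theorem}\label{thm:bound}
For every non-elementary subgroup $\Gamma\subset G$ there is an integer
$N(\Gamma)$ such that, for every $\th\in\C^4$ other than $\th^\circ$, at
most $N(\Gamma)$ points of $\Sol(\th)$ have a finite $\Gamma$-orbit.
\end{theorem}

\begin{remark}\label{rem:sharp}
Neither hypothesis can be dropped, and the bound must depend on $\Gamma$.
The Cayley cubic was discussed above. A hyperbolic element has a Zariski
dense set of periodic points \cite{Xie}. The parabolic element
$(\sigma_2\sigma_3)^k$ fixes every point with $x_1=2\cos(\pi j/k)$,
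$0<j<k$. So an elementary group has infinitely many finite orbits, and
$\langle(\sigma_2\sigma_3)^k,(\sigma_3\sigma_1)^k\rangle$ has at least
$(k-1)^2$ fixed points on every $\Sol(\th)$.
\end{remark}

For the second question of Problem \ref{prob} we use the growth rate
\[
\omega(\Gamma)=\limsup_{n\to\infty}
\#\{\gamma\in\Gamma:|\gamma|\le n\}^{1/n}\le\omega(G)=2 .
\]

\begin{theorem}\label{thm:gap}
There is an absolute constant $\omega_0<2$ with the following property. If
$\Gamma\subset G$ is a subgroup with $\omega(\Gamma)>\omega_0$, then for
every $\th\in\C^4$ each finite $\Gamma$-orbit in $\Sol(\th)$ is contained in
a finite $G$-orbit.
\end{theorem}

Equivalently, a point with infinite $G$-orbit is fixed by an exponentially
small proportion of the words of length $n$, at a rate which is independent
of the point and of the surface.

\section{Rationality of Parameters}\label{sec:rat}

Let $\PVI(\kappa)$ be the sixth Painlev\'e equation on
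$Z=\mathbb{P}^1-\{0,1,\infty\}$, with parameters
$\kappa=(\kappa_0,\dots,\kappa_4)$ normalized as in \cite{Iw}, and let
$\th=\mathrm{rh}(\kappa)$. The Riemann--Hilbert correspondence
\cite{IIS,Iw} maps the non-Riccati solution germs at a base point
bijectively onto the smooth part of $\Sol(\th)$, and carries the action of
$\pi_1(Z)$ to that of $G(2)$. Finite orbits correspond to algebraic
solutions \cite{Iw1,LT}. The set $\mathrm{rh}^{-1}(\th^\circ)$ is the
affine Weyl group orbit of $(1/2,0,0,0,0)$, so it lies in $\frac12\Z^5$.

\begin{corollary}\label{cor}
Let $\Gamma$ be a non-cyclic subgroup of $\pi_1(Z)=G(2)$, and let
$Z_\Gamma\to Z$ be the associated covering.
\begin{enumerate}
\item A $\Gamma$-orbit $\Orb\subset\Sol(\th)$ with more than $N(\Gamma)$
points is finite if and only if $\Orb\subset(2\cos\pi\Q)^3$. In that case
$\th=\th^\circ$ and $2\kappa\in\Z^5$.
\item If $\th\neq\th^\circ$, at most $N(\Gamma)$ non-Riccati solution germs
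of $\PVI(\kappa)$ have finitely many branches on $Z_\Gamma$.
\item If $\omega(\Gamma)>\omega_0$, every non-Riccati solution with finitely
many branches on $Z_\Gamma$ is algebraic.
\end{enumerate}
\end{corollary}

\begin{proof}
The coordinates of the points of an orbit lie in one finitely generated
field, which contains only finitely many elements of $2\cos\pi\Q$. This
gives the ``if'' part of (1). The rest follows from Theorems
\ref{thm:bound} and \ref{thm:gap} and the description of the Cayley cubic.
\end{proof}

In case (3) the theorems of \cite{Iw} thus hold for $\Gamma$-orbits with the
original threshold of seven points.

\section{Common Periodic Points}\label{sec:per}

By a {\sl curve of degree at most $D$} we mean the zero set in $\Sol(\th)$
of a polynomial in $x$ of degree at most $D$ which does not vanish
identically on $\Sol(\th)$. Theorem \ref{thm:bound} is deduced from the
following result.

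\begin{theorem}\label{thm:per}
Let $f,g\in G$ be independent elements of infinite order, with $f$
hyperbolic. There is an integer $D=D(f,g)$ such that, for every
$\th\ne\th^\circ$, the set $\Per(f)\cap\Per(g)\subset\Sol(\th)$ lies on a
curve of degree at most $D$.
\end{theorem}

The Markov surfaces are those with $\th_1=\th_2=\th_3=0$. Abboud
\cite{Ab1} conjectured that on each of them, other than the Cayley cubic,
two automorphisms of positive entropy with a Zariski dense set of common
periodic points have a common iterate. He proved this when $-\th_4$ is $0$,
or $2-2\cos(\pi/q)$ with $q\ge2$ an integer, or transcendental
\cite{Ab1,Ab2}. The group $G$ has finite index in the automorphism group,
and its elements of positive entropy are the hyperbolic ones \cite{Ca}.
Hence Theorem \ref{thm:per} proves the conjecture. By Remark
\ref{rem:sharp} the theorem fails for the parabolic pair
$\sigma_2\sigma_3$, $\sigma_3\sigma_1$.

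It is suggested in \cite{Ab1} that infinitely many common periodic points
might already force a common iterate. This fails on every Markov surface,
so the curve cannot be removed from Theorem \ref{thm:per}.

\begin{theorem}\label{thm:conic}
Let $f=\sigma_2\sigma_1\sigma_3\sigma_1$, $h=(\sigma_2\sigma_3)^2$ and
$g=hfh^{-1}$. Then $f$ and $g$ are independent and hyperbolic, and they have
infinitely many common periodic points on $\Sol(\th)$ whenever
$\th_1=\th_2=0$.
\end{theorem}

In \S\S\ref{sec:farey}--\ref{sec:det} we fix $f$ and $g$ as in Theorem
\ref{thm:per}. Replacing them by their squares, we represent them by
matrices with positive eigenvalues.

\section{The Farey Tessellation}\label{sec:farey}

The vertices of the Farey tessellation are the primitive vectors of
$\Lambda$ up to sign, and its edges are the pairs $\{m,n\}$ with
$\det(m,n)=\pm1$. The group $G$ acts simply transitively on the triangles.
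If $\Delta=\{e_1,e_2,e_3\}$, then $\Delta\gamma$ is at distance $|\gamma|$
from $\Delta$ in the dual trivalent tree. Every element of infinite order
has an {\sl axis} in this tree.

Let $A$ be the coordinate ring of the family of cubics over $\Z[\th]$. For
$m=\pm e_i\gamma$ put $Y_m=-x_i\circ\gamma\in A$ and $\th_m=\th_i$. This is
well defined because the stabilizer $\langle\sigma_j,\sigma_k\rangle$ of
$\pm e_i$ preserves $x_i$. Put also $Y_{jm}=Y_m^j$ for $j\ge0$. Then
$Y_m\circ\gamma=Y_{m\gamma}$. The three functions attached to any triangle
generate $A$, subject only to the cubic equation. For each basis $(m,n)$
of $\Lambda$, this equation says that $Y_{m+n}$ and $Y_{m-n}$ are the two
roots of
\begin{equation}\label{eq:quad}
X^2-(Y_mY_n-\th_{m+n})X+Y_m^2+Y_n^2+\th_mY_m+\th_nY_n+\th_4=0 .
\end{equation}
In particular, if $(n,e)$ is a basis, then $u_k=Y_{n+ke}$ satisfies
\begin{equation}\label{eq:rec}
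u_{k+1}+u_{k-1}=Y_eu_k-\th_{n+(k+1)e},
\end{equation}
where the last term depends only on the parity of $k$.

Now let $\th$ and $x\in\Sol(\th)$ have coordinates in a field with an
absolute value, either non-archimedean or induced by an embedding into
$\C$. Put $|x|=\max|x_i|$ and
\[
\beta=\log\max(1,|\th_1|,\dots,|\th_4|)+
\begin{cases}\log2&\text{(archimedean case)},\\
0&\text{(otherwise)}.\end{cases}
\]
A fixed polynomial over $\Z[\th]$, evaluated at quantities bounded by
$\exp O(\beta)$, is again bounded by $\exp O(\beta)$, with constants
independent of the field. Call a vertex $m$ {\sl small} if
$|Y_m(x)|\le\exp(2\beta)$. By (\ref{eq:quad}) there is an absolute constant
$C_0$ such that
\begin{equation}\label{eq:two}
\log|\gamma x|\le C_0\beta\qquad
\text{if $\Delta\gamma$ has two small vertices.}
\end{equation}
The next lemma is a version of Bowditch's escape argument
\cite{Bow,CL,MPT}.

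\begin{lemma}\label{lem:escape}
If $h\in G$ has infinite order and $\{h^kx\}_{k\in\Z}$ is bounded, then
every Farey edge crossed by the axis of $h$ has a small end.
\end{lemma}

\begin{proof}
Put $\ve=3$ in the archimedean case and $\ve=1$ otherwise, and evaluate all
functions at $x$. If neither end of an edge $\{m,n\}$ is small, the larger
root of (\ref{eq:quad}) has modulus at least
$|Y_mY_n|/\ve>\max(|Y_m|,|Y_n|)$. Changing the sign of $n$, we may assume
that this root is $Y_{m+n}$. The same estimate applies to $\{m,m+n\}$, whose
larger root cannot be $Y_n$ and so is $Y_{2m+n}$. By induction,
$|Y_{pm+qn}|/\ve\ge(|Y_m|/\ve)^p(|Y_n|/\ve)^q$ for coprime $p,q\ge0$. Thus
$|Y_l|\to\infty$ as $l$ runs over the vertices on one side of the edge.
But if the axis crosses the edge, each side contains infinitely many
vertices with bounded values.
\end{proof}

\begin{lemma}\label{lem:bounds}
There is a constant $K=K(f,g)$ for which the following hold.
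\begin{enumerate}
\item If $\{f^kx\}_{k\in\Z}$ is bounded, then $\log|x|\le K\beta$.
\item If $x\in\Per(f)\cap\Per(g)$, then
$\log|g^kx|\le K\beta\log(2+|k|)$ for all $k\in\Z$.
\item Over any algebraically closed field, $f$ has no periodic curve in
$\Sol(\th)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $f$ fixes no vertex, its axis crosses three consecutive edges of
the form $\{m',m\}$, $\{m,n\}$, $\{n,n'\}$. One of $m,n$ is small, say $m$,
and so is one of $n,n'$. Thus one of two fixed triangles has two small
vertices, and (\ref{eq:two}) applies.

(2) If $g$ is hyperbolic, apply (1) to $g$. Otherwise there is a basis
$(n,e)$ with $eg=e$ and $ng=n+re$, $r\neq0$. The sequence $u_k(x)$ is
periodic, and $w_k=u_{k+2}(x)-u_k(x)$ solves the homogeneous form of
(\ref{eq:rec}). So either all $w_k$ vanish, or $Y_e(x)=\zeta+\zeta^{-1}$
with $\zeta$ a root of unity. In the latter case $w_k$ is a sum of
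$O(1+|k|)$ terms $\pm\zeta^jw_0$, $\pm\zeta^jw_1$. In both cases (1) gives
$\log|u_k(x)|\le O(\beta\log(2+|k|))$. The coordinates of $g^kx$ are fixed
polynomials in $\th$, $Y_e(x)$, $u_{rk}(x)$ and $u_{rk+1}(x)$.

(3) Given a periodic irreducible curve, some power of $f$ fixes each of its
places at infinity. At such a place the generic point has a bounded orbit
and $\beta=0$. By (1) no coordinate has a pole there, which is absurd.
\end{proof}

\section{Expansions at Infinity}\label{sec:exp}

Let $\xi:\Lambda\to\R$ be an injective linear form. Let $\F_\xi$ be the ring
of formal sums $\sum_{m\in\Lambda}a_mt^m$, $a_m\in\Z[\th]$, in which for
each $T$ only finitely many $m$ with $\xi(m)\ge-T$ occur. If $a_mt^m$ is
the nonzero term with the largest $\xi(m)$, we call it the {\sl leading
term}, $m$ the {\sl exponent} and $\xi(m)$ the {\sl order}. The series is
{\sl monic} if $a_m=1$. The ring $\F_\xi$ is a complete domain in which monic
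series are invertible. We use the same terms after specializing $\th$ to a
field.

\begin{lemma}\label{lem:basis}
\begin{enumerate}
\item There is a $\Z[\th]$-algebra homomorphism $A\to\F_\xi$ under which
$Y_m$ is monic with exponent $m$ whenever $\xi(m)\ge0$.
\item Over any field, the $Y_m$ with $m\in\Lambda/\pm1$ form a basis of the
coordinate ring of $\Sol(\th)$. For any norm on $\R^2$, the spaces
$V_r=\mathrm{span}\{Y_m:\|m\|\le r\}$ satisfy $V_rV_{r'}\subset V_{r+r'}$
and consist of polynomials of degree $O(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $(m,n)$ is a basis with $\xi(m)>\xi(n)>0$, and that
$Y_m,Y_n$ are monic with exponents $m,n$. Put $X=Y_mY_n\tau$ in
(\ref{eq:quad}). The equation becomes $\tau^2-\tau=0$ up to terms of
negative order. By Hensel's lemma one root $X$ is monic with exponent $m+n$.
The product of the roots shows that the other is monic with exponent $m-n$.
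For one such basis, send $Y_m,Y_n$ to $t^m,t^n$ and $Y_{m+n}$ to the first
root. This defines a homomorphism, and the assertion passes from each
triangle to its neighbours.

(2) The $Y_m$ are linearly independent by (1). Put
$\langle m\rangle=\max(|m_1|,|m_2|,|m_1-m_2|)$. This norm is additive on each
of the six sectors cut out by the $\pm e_i$. Induction on the distance from
$\Delta$, using $Y_{m+n}=Y_mY_n-Y_{m-n}-\th_{m+n}$, gives
$\deg Y_m\le\langle m\rangle$. For an integer $r\ge 0$ there are
$1+3r(r+1)/2$ classes $\pm m$ with $\langle m\rangle\le r$. This is the
dimension of the space of polynomials of degree at most $r$ modulo a cubic,
so the $Y_m$ span. If $Y_l$ occurs in $Y_mY_n$, then
$|\xi(l)|\le|\xi(m)|+|\xi(n)|$ for every injective $\xi$ by (1), hence for
every $\xi$. By duality $\|l\|\le\|m\|+\|n\|$.
\end{proof}

This basis is the familiar basis of multicurves; compare \cite{CM}.

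Let $\lambda>1$ be the larger eigenvalue of $f$. Choose eigenvectors with
$\eta_\pm f=\lambda^{\pm1}\eta_\pm$ and $\det(\eta_-,\eta_+)>0$, and write
\[
m=m^+\eta_++m^-\eta_-,\qquad \|m\|=|m^+|+|m^-| .
\]
From now on $V_r$ refers to this norm, $\xi(m)=m^+$, and we regard $A$ as a
subring of $\F=\F_\xi$. Call $m$ {\sl positive} if $m^+>0$. For monic
series we write $\varphi\equiv\psi\bmod T$ if $\varphi/\psi-1$ has order at
most $-T$. A {\sl chart} is a homomorphism $m\mapsto z^m$ from $\Lambda$ to
$\F^\times$ such that each $z^m$ is monic with exponent $m$. Every element
of $\F$ has a unique expansion in the monomials of a given chart, with the
same exponent and leading coefficient.

For primitive positive $e$ let $s_e$ be the monic series of exponent $e$
with $s_e+s_e^{-1}=Y_e$, and put $s_{je}=s_e^j$ for $j\ge1$. Completing $e$
to a basis $(n,e)$, set
\begin{equation}\label{eq:W}
W_e=1+\frac{\th_eY_e+\th_4+4}{Y_e^2-4}
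+\frac{\th_n^2+\th_{n+e}^2+\th_n\th_{n+e}Y_e}{(Y_e^2-4)^2},\qquad
\log W_e=\sum_{j\ge1}j\,\Omega_{je}\,s_e^{-j}.
\end{equation}
The coefficient $\Omega_{je}\in\Q[\th]$ depends only on $j$ and on $e$
modulo $2$, and
\begin{equation}\label{eq:Omega}
\Omega_e=\th_e,\qquad 2\Omega_{2e}=\th_4+4-\th_e^2/2 .
\end{equation}
For positive $m$ let $\Sigma(m)$ be the set of lattice points in the open
cone spanned by $m$ and $\eta_+$.

\begin{lemma}\label{lem:product}
There is a chart $z$ such that, for all positive $m\in\Lambda$,
\begin{equation}\label{eq:product}
\log\frac{s_m}{z^m}=\sum_{n\in\Sigma(m)}|\det(m,n)|\,\Omega_n\,s_n^{-1}.
\end{equation}
\end{lemma}

The $W_e$ are the wall functions of the scattering diagram of the cubic
surface found by Gross, Hacking, Keel and Siebert \cite{GHKS}. For $\th=0$ a
related product over simple geodesics was obtained by Hines \cite{Hi}. The
chart $z$ is a formal version of the coordinates in which $f$ is monomial at
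infinity \cite{Ca}. We give a direct proof.

\begin{proof}
For a basis $(m,n)$ of positive vectors let $z_{m,n}$ be the chart sending
$m,n$ to $s_m,s_n$. With $X=Y_{m+n}$, equation (\ref{eq:quad}) reads
\[
\Bigl(X-s_ms_n-\frac1{s_ms_n}\Bigr)
\Bigl(X-\frac{s_m}{s_n}-\frac{s_n}{s_m}\Bigr)
=-(\th_mY_m+\th_nY_n+\th_{m+n}X+\th_4+4).
\]
The second factor has order $(m+n)^+$, so the first has order at most $0$.
Hence $s_{m+n}\equiv s_ms_n\bmod(m+n)^+$. Taking mediants repeatedly, we get
\begin{equation}\label{eq:cone}
s_l\equiv z_{m,n}^l\bmod(m+n)^+
\end{equation}
for all nonzero lattice points $l$ in the closed cone spanned by $m,n$.
So the charts $z_{m,n}$ converge to a chart $z$ as their cones shrink to the
irrational ray through $\eta_+$. Moreover
$z^l\equiv z_{m,n}^l\bmod(m+n)^+$ for all $l$, whenever the cone contains
$\eta_+$.

Next we compare adjacent charts. Let $n,e,n'$ be positive with
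$\det(n,e)=\det(e,n')=\ve=\pm1$, so that $n+n'=de$ for an integer $d$. Put
$s=s_e$ and $Y=Y_e$. Solving (\ref{eq:rec}) in $\F$ gives
$u_k=\alpha s^k+\alpha's^{-k}+p_k$, where $p_k$ has period two and
\[
p_0=\frac{2\th_n+\th_{n+e}Y}{Y^2-4},\qquad
p_1=\frac{2\th_{n+e}+\th_nY}{Y^2-4}.
\]
The cubic relation between $Y,u_0,u_1$ becomes
\[
(4-Y^2)\alpha\alpha'+\tfrac12(\th_np_0+\th_{n+e}p_1)+Y^2+\th_eY+\th_4=0,
\]
that is, $\alpha\alpha'=W_e$. As $k\to+\infty$ we have
$u_ks^{-k}\to\alpha$ and $u_{-k}s^{-k}\to\alpha'$, where
$u_{-k}=Y_{n'+(k-d)e}$. If $(n+e)^+$ and $(n'+e)^+$ are at least $T$, then
(\ref{eq:cone}) gives $\alpha\equiv s_n$ and
$\alpha'\equiv s_{n'}s^{-d}\bmod T$. Therefore
\begin{equation}\label{eq:wall}
z_{n,e}^l\equiv z_{e,n'}^l\,W_e^{\,\ve\det(l,e)}\bmod T
\qquad(l\in\Lambda),
\end{equation}
as one checks for $l=e$ and $l=n$.

Finally let $m$ be primitive and positive, and let $T>0$. Choose positive
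vectors $m=n_0,n_1,\dots,n_r$, with all $\det(n_i,n_{i+1})$ equal to the
same $\ve=\pm1$, such that the last cone contains $\eta_+$. By inserting
mediants, and discarding the cones beyond $\eta_+$, we arrange that all
$(n_i+n_{i+1})^+\ge T$. Then every primitive $e\in\Sigma(m)$ with $e^+<T$ is
among $n_1,\dots,n_{r-1}$, while $W_e\equiv1\bmod T$ if $e^+\ge T$.
Multiplying the relations (\ref{eq:wall}) for $l=m$ and letting
$T\to\infty$, we obtain $s_m=z^m\prod W_e^{|\det(m,e)|}$, the product being
over the primitive $e\in\Sigma(m)$. This is (\ref{eq:product}) for primitive
$m$, and both sides of (\ref{eq:product}) are homogeneous in $m$.
\end{proof}

\begin{lemma}\label{lem:equiv}
\begin{enumerate}
\item The automorphism $f_*:z^m\mapsto z^{mf}$ of $\F$ multiplies orders by
$\lambda$ and sends $Y_m$ to $Y_{mf}$.
\item Given a closed cone whose nonzero vectors are all positive, there is
$\delta>0$ such that $Y_m\equiv z^m\bmod\delta$ for all its lattice points.
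\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\Sigma(mf)=\Sigma(m)f$ and $\Omega_{nf}=\Omega_n$, the series
$s'_m=f_*^{-1}(s_{mf})$ also satisfy (\ref{eq:product}). Fix $m$ and let
$\delta>0$ be the minimum of $n^+$ on $\Sigma(m)$. If
$s'_l\equiv s_l\bmod T$ for all $l\in\Sigma(m)\cup\{m\}$, then
(\ref{eq:product}) gives the same modulo $T+\delta$. Starting from $T=0$ we
get $s'_m=s_m$.

(2) Enlarge the cone so that it is convex and contains $\eta_+$. Let
$\delta$ be the minimum of $n^+$ over its nonzero lattice points. Then
$Y_m\equiv s_m\equiv z^m\bmod\delta$ by (\ref{eq:product}).
\end{proof}

\section{Growth of Coefficients}\label{sec:coef}

Let $\Pi=\{n\in\Lambda:n^+>0,\ n^->0\}$. The norm is additive on $\Pi$.
Fix a primitive $a\in\Pi$ and write
\[
Y_a=\sum_l c_l\,z^l,\qquad c_l\in\Z[\th].
\]

\begin{lemma}\label{lem:coef}
Let $\th$ have coordinates in a field of characteristic zero.
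\begin{enumerate}
\item If $\th\neq\th^\circ$, then $\Omega_n(\th)\ne0$ for some $n\in\Pi$.
Call such an $n$ of least norm {\sl minimal} for $\th$. There are $r_0,k_1$,
independent of $\th$, such that every minimal $n$ satisfies $\|n\|\le r_0$
and
\[
c_{a-nf^k}(\th)=\det(af^{-k},n)\,\Omega_n(\th)\qquad(k\ge k_1).
\]
\item If the $c_l(\th)$ are bounded for a non-archimedean absolute value
which is trivial on $\Q$, then $|\th_i|\le1$ for $i=1,2,3,4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the ring of all formal series in the $z^{-n}$,
$n\in\Pi\cup\{0\}$. Iterating (\ref{eq:product}) shows that $s_m/z^m$ and
its inverse belong to this ring for $m\in\Pi$. Their coefficients at
$z^{-n}$, $n\ne0$, are polynomials over $\Q$, without constant term, in the
$\Omega_{n'}$ with $n'\in\Pi$ and $\|n'\|\le\|n\|$. For $m\in\Lambda$ put
\[
L(m)=\sum_{n\in\Pi}\det(m,n)\,\Omega_n\,s_n^{-1},\qquad
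\exp L(m)=\sum_n \pi_n(m)\,z^{-n}.
\]
Then $L(m)$ is linear in $m$ and $\pi_n(m)$ is polynomial in $m$. For
$n\in\Pi$, the coefficients of $z^{-n}$ in $L(m)$ and in $\exp L(m)$ both
have the form
\begin{equation}\label{eq:tri}
\det(m,n)\,\Omega_n+(\text{terms in the $\Omega_{n'}$ with
$\|n'\|<\|n\|$}),
\end{equation}
where the bracket is a polynomial over $\Q$ without constant term.

Take $m=af^{-k}$. As $k\to\infty$, the sets $\Sigma(m)$ exhaust $\Pi$ and
$m^-\to\infty$. For fixed $n$ and large $k$, the coefficient of $z^{m-n}$ is
therefore $\pi_n(m)$ in $s_m$, by (\ref{eq:product}), and $0$ in $s_m^{-1}$.
Applying $f_*^k$ we obtain an identity in $\Q[\th]$:
\begin{equation}\label{eq:cp}
c_{a-nf^k}=\pi_n(af^{-k})\qquad(k\ge k(n)).
\end{equation}
Since $\Pi$ contains primitive vectors of all three classes modulo $2$,
assertion (1) follows from (\ref{eq:Omega}), (\ref{eq:tri}) and
(\ref{eq:cp}).

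For (2), suppose that $|c_l|\le B$ for all $l$, and fix $n$. By
(\ref{eq:cp}) and the linearity of $L$, we have $|\pi_n(m)|\le B^2$ for
$m=af^{-k}+af^{-k'}$ with $k,k'$ large. These points are Zariski dense in the
plane, because the $af^{-k}$ are Zariski dense in a hyperbola. So the value
of $\pi_n$ at any lattice point is a $\Q$-linear combination of its values at
these points, and $|\pi_n(m)|\le B^2$ for all $m\in\Lambda$.

The supremum of the absolute values of the coefficients is a multiplicative
norm on bounded series. Indeed, Gauss's lemma applies if the coefficient of
$z^{-n}$ is weighted by $r^{\|n\|}$ with $r<1$, and we may let $r\to1$. All
powers $(\exp L(m))^j=\exp L(jm)$ have norm at most $B^2$. Hence
$\exp L(m)$, and with it $L(m)$, has norm at most $1$. Induction on $\|n\|$
in (\ref{eq:tri}) gives $|\Omega_n|\le1$ for $n\in\Pi$, and (\ref{eq:Omega})
finishes the proof.
\end{proof}

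From now on $\K$ denotes $\C$ or $\C_p$ with its standard absolute value.
We make assertion (2) uniform by a rescaling argument of a standard kind;
compare \cite{GY}.

\begin{lemma}\label{lem:large}
Given $C>0$, there are a number $b\ge2$ and a finite set
$\Lambda_0\subset\Lambda$ with the following property. Let $\th\in\K^4$ have
$\beta>0$. If $\beta\ge b$, or if $\K=\C_p$ with $p\ge b$, then
$\log|c_l(\th)|\ge C\beta$ for some $l\in\Lambda_0$.
\end{lemma}

\begin{proof}
Otherwise there is, for each $j\geq2$, a counterexample
$\th^{(j)}\in\K_j^4$ with $b=j$ and $\Lambda_0=\{l:\|l\|\le j\}$. Along a
diagonal subsequence the finite limit
$|P|_*=\lim|P(\th^{(j)})|^{1/\beta_j}$ exists for every $P\in\Z[\th]$.
For each $j$, either $\beta_j\ge j$ or $\K_j=\C_p$ with $p\ge j$. Hence
$|\cdot|_*$ is a multiplicative ultrametric seminorm, equal to $1$ on
nonzero integers. It induces an absolute value on the fraction field of the
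quotient by its kernel. We have $\log\max|\th_i|_*=1$ and
$\log|c_l|_*\le C$ for all $l$, contrary to Lemma \ref{lem:coef}(2).
\end{proof}

\section{Small Monic Polynomials}\label{sec:small}

Fix $K\ge1$. For $\th\in\K^4$ let $E$ be the set of $\K$-points $x$ of
$\Sol(\th)$ such that
\begin{equation}\label{eq:E}
\log|f^kx|\le K\beta,\qquad\log|g^kx|\le K\beta\log(2+|k|)
\qquad(|k|\le k_0).
\end{equation}
No constant below depends on $\th$, $\K$ or $k_0$. Each estimate on $E$ uses
a finite set of iterates, independent of $\th$ and $\K$, and is asserted
for $k_0$ large enough to include them. Only finitely many such estimates
enter the proof of Proposition \ref{prop:key}, where $k_0$ is chosen last.

\begin{lemma}\label{lem:families}
\begin{enumerate}
\item For each $m\in\Lambda$ with $m^+\ge0$ there is a monic $Q_m\in A$ of
exponent $m$, lying in $V_{\|m\|}$, such that
$\log|Q_m|\le O(\beta\log(2+\|m\|))$ on $E$.
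\item There are $\delta>0$ and a translate $U$ of a nonempty open cone such
that, for each $m\in U\cap\Lambda$, some $P_m\in A$ satisfies
$P_m\equiv z^m\bmod\delta$ and $\log|P_m|\le O(\beta\log^2(2+\|m\|))$ on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $Q_0=1$. We treat $m\in\Pi$; the quadrant $m^+>0>m^-$ is treated in
the same way. If $m^+m^->2\lambda a^+a^-$, choose $k$ with
$m^+/(2\lambda)<(af^k)^+\le m^+/2$. Then $m-af^k\in\Pi$, and the product of
its two coordinates is at most $(1-\frac1{2\lambda})m^+m^-$. The vectors of
$\Pi$ with $m^+m^-\le2\lambda a^+a^-$ form finitely many $f$-orbits. So $m$
is a sum of $O(\log(2+\|m\|))$ vectors $l\in\Pi$ taken from finitely many
$f$-orbits. Let $Q_m$ be the product of the corresponding $Y_l$.

(2) Let $\eta$ be an eigenvector of $g$ for its largest eigenvalue. By
independence it is parallel to neither of $\eta_\pm$, and we take it
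positive. Choose $a'\in\Lambda$, not an eigenvector of $g$, such that the
vectors $a'g^k$, $k\ge0$, are positive and tend in direction to $\eta$.

For $t\ge0$, the vector $t\eta$ is within a bounded distance of a sum of
$O(\log(2+t))$ vectors $a'g^k$ with $0\le k\le O(1+t)$. If $g$ is parabolic,
one vector suffices. If $g$ is hyperbolic with eigenvalue $\lambda'>1$, then
$a'g^k=c\lambda'^k\eta+O(\lambda'^{-k})$ with $c>0$, and we expand $t/c$ in
base $\lambda'$. The same holds for $t\eta_+$ and the vectors $af^k$. Thus
every point of the cone spanned by $\eta_+,\eta$ is within a fixed distance
$C$ of a sum of these two kinds.

Let $U$ be the translate of the interior of this cone by a vector $m_0$ with
$m_0^+>C$. Each $m\in U\cap\Lambda$ is then a sum of $O(\log(2+\|m\|))$
vectors $af^k$, $a'g^k$ with $0\le k\le O(1+\|m\|)$, and of one vector from a
fixed finite set of positive lattice vectors. All these summands $l$ lie in
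one cone as in Lemma \ref{lem:equiv}(2). Let $P_m$ be the product of the
$Y_l$.
\end{proof}

We say that $\th\in\K^4$ is {\sl $D$-good} if there is a monic $R\in V_D$,
with coefficients in $\K$, such that $\log|R|\le-\beta$ on $E$.

Fix $C_1$ such that $|Y_a(f^kx)|\le\rho:=\exp(C_1\beta)$ for $x\in E$ and
$|k|\le k_0$. If $\Phi(Y,z)$ is a polynomial in $Y$ and a Laurent polynomial
in $z=(z_1,z_2)$ over $\K$, put
\[
\|\Phi\|=\sup\{|\Phi(Y,z)|:|Y|\le\rho,\ |z_1|=|z_2|=1\}.
\]
The next lemma is the central step. It allows us to treat the formal
monomials $z^m$ as though they were functions of modulus one on $E$. The
element $g$ has given us approximations $P_m$ to $z^m$ with a fixed
precision, and rescaling by $f$ makes this precision sufficient.

\begin{lemma}\label{lem:amplify}
Given $r,\ve>0$, there is $D$ with the following property. Let $\Phi$ have
degree at most one in $Y$ and involve only monomials $z^\mu$ with
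$\|\mu\|\le r$. Suppose that the series $\Phi(Y_a,z)$ has leading term
$cz^l$, where $\|l\|\le r$ and $\|\Phi\|\le|c|\exp(-\ve\beta)$. Then $\th$
is $D$-good.
\end{lemma}

\begin{proof}
For $j\ge2$ write $\Phi^j=\sum_{\|\mu\|\le jr}\Phi_{j,\mu}(Y)z^\mu$. Cauchy's
inequality gives $|\Phi_{j,\mu}(Y)|\le\|\Phi\|^j$ for $|Y|\le\rho$. Let
$k\ge0$ be the least integer with $\lambda^{-k}j(a^++2r)<\delta$. Then
$\lambda^k=O(j)$ and $\|\mu f^{-k}\|=O(j^2)$. So we can choose
$\nu\in\Lambda$ of norm $O(j^2)$ such that all $\nu+\mu f^{-k}$ lie in $U$.
Put
\[
R=c^{-j}\sum_\mu\Phi_{j,\mu}(Y_{af^{-k}})\,P_{\nu+\mu f^{-k}} .
\]
If each $P_m$ is replaced by $z^m$, this becomes
$c^{-j}z^\nu f_*^{-k}(\Phi(Y_a,z)^j)$ by Lemma \ref{lem:equiv}(1). That series
is monic, of order at least $\nu^+-\lambda^{-k}jr$. The replacement causes an
error of order at most $\nu^++\lambda^{-k}j(a^++r)-\delta$, which is smaller.
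Hence $R$ is monic. The sum has $O(j^2)$ terms, so on $E$ we have
\[
\log|R|\le\bigl(-\ve j+O(\log^2j)\bigr)\beta .
\]
Fix $j$ so large that the bracket is at most $-1$. The choices of $j,k,\nu$
do not depend on $\Phi$, $\th$ or $\K$, so $R$ lies in a fixed space $V_D$.
\end{proof}

\begin{lemma}\label{lem:good}
\begin{enumerate}
\item There are $b\ge2$ and $D$ such that $\th\in\K^4$ is $D$-good if
$\beta\ge b$, or if $\K=\C_p$ with $p\ge b$.
\item For each $b'>0$ there is $D'$ such that $\th\in\C^4-\{\th^\circ\}$ is
$D'$-good if $\beta\le b'$ and $\log|\Omega_n(\th)|\ge-b'$ for some minimal
$n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\beta=0$, take $R=1$. Otherwise apply Lemma \ref{lem:large} with
$C=C_1+1$. List the vectors $l$ with $c_l\neq0$ in $\Z[\th]$ by decreasing
$l^+$, as $l_1,l_2,\dots$, and choose $I$ such that those in $\Lambda_0$ are
among the first $I$. Some $|c_{l_i}|$ with $i\le I$ is at least
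$\rho\exp\beta$. Hence there is $i\le I$ with
\[
|c_{l_i}|\ge\exp(\beta/I)\max(\rho,|c_{l_1}|,\dots,|c_{l_{i-1}}|).
\]
Put $\Phi=Y-\sum_{i'<i}c_{l_{i'}}z^{l_{i'}}$. The leading coefficient of
$\Phi(Y_a,z)$ is $c_{l_i}$, and $\|\Phi\|\le|c_{l_i}|\exp(-\beta/I)$, up to a
factor $I$ when $\K=\C$. Increase $b$ so that $b\ge2I\log I$. Then Lemma
\ref{lem:amplify} applies with $\ve=1/(2I)$.

(2) We have $\det(af^{-k},n)\to\infty$ as $k\to\infty$. By Lemma
\ref{lem:coef}(1), there is therefore a vector $l$, in a finite set
depending only on $b'$, with $|c_l|\ge\rho+1$. Put $u=\overline{c_l}/|c_l|$
and
\[
\Psi=uYz^{-l}-\sum_{m^+>l^+}
\bigl(uc_mz^{m-l}-\overline{uc_m}\,z^{l-m}\bigr).
\]
The sum is finite, and the leading term of $\Psi(Y_a,z)$ is the constant
$|c_l|$. On the unit torus the sum is purely imaginary, so
$\mathrm{Re}\,\Psi\le\rho$ when $|Y|\le\rho$. Also $\|\Psi\|\le M$ for a
constant $M$ depending only on $b'$. Put $\Phi=1+\Psi/M^2$. Then
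\[
\|\Phi\|\le\Bigl(1+\frac{2\rho+1}{M^2}\Bigr)^{1/2}
\le1+\frac{\rho+1/2}{M^2},
\]
while the leading coefficient of $\Phi(Y_a,z)$ is at least
$1+(\rho+1)/M^2$. As $\rho$ and $\beta$ are bounded, Lemma
\ref{lem:amplify} applies with $r,\ve$ depending only on $b'$.
\end{proof}

\section{The Product Formula}\label{sec:det}

We now use Fekete's determinant argument, with monic polynomials in several
variables as in \cite{Za}. The separate treatment of parameters of large
and of bounded height follows DeMarco, Krieger and Ye \cite{DKY}.

\begin{proposition}\label{prop:key}
There are integers $D_0,k_0$, depending only on $f,g,K$, with the following
property. Let $\th\in\overline{\Q}^4-\{\th^\circ\}$. Then the algebraic
points of $\Sol(\th)$ which satisfy $(\ref{eq:E})$ under every embedding of
$\overline{\Q}$ into $\C$ or any $\C_p$ lie on a curve of degree at most $D_0$.
\end{proposition}

\begin{proof}
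Let $q$ be a large integer, and suppose that no nonzero element of $V_q$
vanishes at all these points. The $Q_m$ with $m^+\ge0$ and $\|m\|\le q$ form
a basis of $V_q$, so we can choose $\dim V_q=O(q^2)$ points $x^{(i)}$ among
them with
\[
J=\det\bigl(Q_m(x^{(i)})\bigr)\ne0 .
\]
Let $F$ be a number field containing the coordinates of $\th$ and of the
$x^{(i)}$. Give each place $v$ the weight $w_v=[F_v:\Q_v]/[F:\Q]$, and put
$H=\sum_vw_v\beta_v\ge\log2$.

We claim that there are $D\ge1$ and $c>0$, depending only on $f,g,K$, such
that the set $S$ of places at which $\th$ is $D$-good satisfies
\begin{equation}\label{eq:share}
\sum_{v\in S}w_v\beta_v\ge cH .
\end{equation}
The places not covered by Lemma \ref{lem:good}(1) have $\beta_v<b$ and lie
over $\infty$ or over a prime less than $b$. They contribute at most $b^2$ to
$H$, which settles the case $H\ge2b^2$. Suppose that $H<2b^2$. Let $n$ be
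minimal for $\th$, and put $\Omega=\Omega_n(\th)\neq0$. Since $\|n\|\le r_0$,
the height
\[
\sum_vw_v\log^+|\Omega^{-1}|_v=\sum_vw_v\log^+|\Omega|_v
\]
is at most a constant $H_1$. Put $b'=\max(8b^2,4H_1)$. The archimedean places
with $\beta_v>b'$ have total weight at most $1/4$, and so do those with
$\log|\Omega|_v<-b'$. Lemma \ref{lem:good}(2) covers the other archimedean
places, and they contribute at least $\frac12\log2$. This proves
(\ref{eq:share}).

At every place, Lemma \ref{lem:families}(1) gives
$\log|J|_v\le O(q^2\log q)\beta_v$. At $v\in S$ we can do better. Let
$R\in V_D$ be the small monic polynomial, let $\mu$ be its exponent, and put
$j=\lfloor q/(8D)\rfloor$, so that $\|j\mu\|\le q/8$. For each $m$ with
$m^+\ge q/4$ and $\|m\|\le q/2$, replace $Q_m$ by $R^jQ_{m-j\mu}$. The new
polynomial lies in $V_q$ and is monic with exponent $m$. So the change of
basis is unitriangular and does not alter $J$. The number of these $m$ is at
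least a positive constant times $q^2$, and each of them improves the estimate
by $j\beta_v$. By the product formula and (\ref{eq:share}),
\[
0=\sum_vw_v\log|J|_v\le(Cq^2\log q-c'q^3)H,
\]
where $C,c'>0$ depend only on $f,g,K$. Fix $q$ so large that this is
impossible, and then fix $k_0$ so as to include all the iterates used. The
elements of $V_q$ have bounded degree by Lemma \ref{lem:basis}.
\end{proof}

To pass to complex parameters we specialize. By the Nullstellensatz, a
finitely generated $\Q$-subalgebra of $\C$ has a homomorphism to
$\overline{\Q}$ under which any given finite set of nonzero elements stays
nonzero.

\begin{proof}[Proof of Theorem \ref{thm:per}]
Take $K$ from Lemma \ref{lem:bounds} and $D_0$ from Proposition
\ref{prop:key}. Suppose that the common periodic points lie on no curve of
degree at most $D_0$. Then the determinant of the values of the $Y_m$,
$\langle m\rangle\le D_0$, at suitable common periodic points is nonzero.
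Specialize $\th$ and these points to $\overline{\Q}$, keeping the
determinant nonzero and $\th\ne\th^\circ$. The points remain periodic, so
they satisfy (\ref{eq:E}) at every place. This contradicts Proposition
\ref{prop:key}.
\end{proof}

\section{From Curves to Finite Sets}

\begin{lemma}\label{lem:bezout}
Given a hyperbolic $f$ and an integer $D$, there is $N$ with the following
property. For every $\th$ and every curve $X\subset\Sol(\th)$ of degree at
most $D$, at most $N$ points $x$ satisfy $x,fx,\dots,f^{3D}x\in X$.
\end{lemma}

\begin{proof}
The curve $X$ has at most $3D$ irreducible components. If the set in
question contained an irreducible curve, two of its images under
$1,f,\dots,f^{3D}$ would coincide, contrary to Lemma \ref{lem:bounds}(3). So
the set is finite. It is defined by equations of bounded degree, and
B\'ezout's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
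Choose independent hyperbolic $f,g\in\Gamma$. The set of points with finite
$\Gamma$-orbit is $f$-invariant and lies in $\Per(f)\cap\Per(g)$. Apply
Theorem \ref{thm:per} and Lemma \ref{lem:bezout}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Fix, once and for all, independent hyperbolic $f,g\in G$ with positive
eigenvalues. Take $D_0,k_0$ from Proposition \ref{prop:key} with $K=2C_0$,
and $N$ from Lemma \ref{lem:bezout} with $D=D_0$. Put
\[
r=N+(3D_0+k_0)\max(|f|,|g|)+1,\qquad\omega_0=(4^r-1)^{1/(2r)}<2 .
\]
Let $x$ have an infinite $G$-orbit, and let $G_x$ be its stabilizer. Passing
to a subgroup of finite index does not change the growth rate, so it is
enough to prove $\omega(G_x)\le\omega_0$. We may assume that $G_x$ is
infinite. The union $\T$ of the axes of its elements of infinite order is
then its minimal invariant subtree.

We claim that $\T$ contains no ball of radius $r$. Otherwise, after moving
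$x$ in its orbit, we may assume that the ball is centred at $\Delta$. As
$\T$ is not a line, $G_x$ is non-elementary. This excludes $\th=\th^\circ$,
where the fixed points of hyperbolic elements have finite $G$-orbits. Choose
finitely many elements of $G_x$ whose axes cover the ball. Since the orbit is
infinite, we can also choose $N+1$ distinct points $\gamma x$ with
$|\gamma|\le N$. Specialize $\th$ and $x$ to $\overline{\Q}$, keeping these
points distinct and $\th\neq\th^\circ$. The chosen elements still fix $x$.

If $|\gamma|<r$, then at every place each side of $\Delta\gamma$ has a small
end, by Lemma \ref{lem:escape}. So $\Delta\gamma$ has two small vertices,
and $\log|\gamma x|\le C_0\beta$. It follows that all the points
$f^i\gamma x$ with $0\le i\le3D_0$ and $|\gamma|\le N$ satisfy (\ref{eq:E})
at every place. By Proposition \ref{prop:key} they lie on one curve of degree
at most $D_0$. This contradicts Lemma \ref{lem:bezout} and proves the claim.

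A nontrivial path without backtracking can be prolonged by $2r$ steps in
$4^r$ ways, and these prolongations together cover a ball of radius $r$. So
at most $4^r-1$ of them stay in $\T$. Hence $\T$ has $O(\omega_0^n)$ vertices
within distance $n$ of $\Delta$. All the triangles $\Delta\gamma$,
$\gamma\in G_x$, are at the same distance from $\T$, and so
$\omega(G_x)\le\omega_0$.
\end{proof}

\begin{remark}
The proof gives the conclusion of Theorem \ref{thm:gap} whenever the axes of
$\Gamma$ cover a ball of radius $r$. The axes of the commutator subgroup of
$G(2)$ cover the whole tree, since that subgroup is infinite and normal. So
there are finitely generated subgroups of infinite index which have exactly
the same points with finite orbit as $G$, on every $\Sol(\th)$.
\end{remark}

\section{An Exceptional Conic}

The source of periodic points in Theorem \ref{thm:conic} is a reversing
involution, as in \cite[Proposition 7.1]{DF}. The additional feature here is
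that its fixed curve is also fixed pointwise by a parabolic element.

\begin{proof}[Proof of Theorem \ref{thm:conic}]
The matrix of $f$ has determinant $1$ and trace $\pm6$, so $f$ and $g$ are
hyperbolic. If they had a common power, the parabolic element $h^2$ would
preserve the irrational eigenlines of $f$. So they are independent.

Let $\th_1=\th_2=0$, and let $X$ be the conic $x_1=0$ in $\Sol(\th)$. On $X$
the involutions $\sigma_2$ and $\sigma_3$ act by $x_2\mapsto-x_2$ and
$x_3\mapsto\th_3-x_3$. Thus $h$ fixes $X$ pointwise, and every $f$-periodic
point of $X$ is $g$-periodic.

The sign change of $(x_1,x_2)$ commutes with $G$. Composing it with
$\sigma_2$ gives the involution $\iota(x)=(-x_1,x_2+x_1x_3,x_3)$, which fixes
$X$ pointwise and satisfies $\iota f\iota=f^{-1}$. Hence, in any
characteristic,
\begin{equation}\label{eq:rev}
x\in X,\ f^nx\in X\quad\Longrightarrow\quad f^{2n}x=x .
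\end{equation}
Put $c=\th_3^2/4-\th_4$, and consider the injective map
\[
x(t)=\Bigl(0,\ \frac{t+c/t}2,\ \frac{\th_3}2+\frac{t-c/t}{2\sqrt{-1}}\Bigr)
\in X\qquad(t\ne0).
\]
Suppose that $x(t)$ is $f$-periodic only for $t=t_1,\dots,t_r$. By
(\ref{eq:rev}), for $n\ge1$ the first coordinate of $f^nx(t)$ has the form
$b_nt^d\prod_j(t-t_j)^{d_j}$ with $d_j\geq 0$. Its leading coefficient $b_n$
lies in the ring $\Z[\frac12,\sqrt{-1},\th_3,\th_4,t_1,\dots,t_r]$. Reduce
modulo a maximal ideal of this ring; the residue field is finite. In its
algebraic closure choose $t$ different from $0$ and from the reductions of
the $t_j$. Being defined over a finite field, $x(t)$ has some period $n$, so
$b_n$ reduces to zero. By (\ref{eq:rev}), $f^{2n}$ then fixes the whole
reduced curve $t\mapsto x(t)$. This contradicts Lemma \ref{lem:bounds}(3).
\end{proof}

We end with two questions which our method leaves open. The analogue for
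plane automorphisms \cite{GZ} suggests that the curves in the second
question always come from reversing involutions.

\begin{problem}
Let $\th\ne\th^\circ$. Is the length of a {\sl single} finite orbit of a
non-elementary subgroup bounded by an absolute constant? Which curves carry
infinitely many common periodic points of two independent hyperbolic
elements?
\end{problem}

\end{document}
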